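\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{tab}[equation]{Table}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\w}{\wedge}
\newcommand{\imm}{\operatorname{imm}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title[Immersion dimension of complex projective space]
{The immersion dimension of complex projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Immersions, complex projective space, Adams filtration, James numbers}
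\subjclass[2020]{57R42, 55S35, 55T15}

\begin{abstract}
Let $\al(n)$ be the sum of the binary digits of $n$. We find the least dimension of a Euclidean space in which $CP^n$ immerses for every $n$ with $\al(n)$ sufficiently large and for every $n\ge4$ with $\al(n)\le8$. For all other $n\ge 4$ we find it to within 1. It lies between $4n-2\al(n)$ and $4n-2\al(n)+3$, and is read off from a power of $\log(1+t)/t$. The rule has an exception when $\al(n)=5$, where we show that an immersion claimed by Crabb, and questioned by Davis, does not exist.
\end{abstract}
\maketitle

\section{Main theorems}\label{intro}
Our subject is $\imm(n)$, the least $k$ such that $CP^n$ immerses in $\R^k$. We write $\al(n)$ for the sum of the binary digits of $n$, and $\nu(-)$ for the 2-adic valuation.

\begin{thm}\label{A} Let $n\ge4$.

$(a)$ If $n$ is even and $\al(n)\equiv r$ mod $4$ with $r=1$ or $2$, then $\imm(n)=4n-2\al(n)+r$.

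$(b)$ In all other cases $\imm(n)$ is $4n-2l$ or $4n-2l+1$, where
$$l=\begin{cases}\al(n)-1&\text{if $n$ is even and $\al(n)\equiv3$ mod $4$,}\\
\al(n)&\text{otherwise.}\end{cases}$$
\end{thm}

To choose between the two values in (b), put
$$f(t)=\log(1+t)/t,\qquad f(t)^{2n+1-l}=\sum c_it^i,$$
and define \emph{Condition K} as follows.
\begin{itemize}
\item If $l=\al(n)$, it says that $\nu(c_{l-1})=\nu(c_l)<\nu(c_i)$ for all $i<l-1$ and, in case $l\equiv1$ mod 4, also that $\nu(c_{l+1})=\nu(c_l)-2$.
\item If $l=\al(n)-1$, it says that $\nu\big(\sum_{i=0}^l\binom n{l-i}c_i\big)=\min_{i\le l}\nu(c_i)$.
\end{itemize}

\begin{thm}\label{B} Let $n$ be as in Theorem \ref{A}(b). If $CP^n$ immerses in $\R^{4n-2l}$, then Condition K holds. There is a constant $\al_0$ such that the converse is true for every $n$ with $\al(n)\ge\al_0$.
\end{thm}

\begin{thm}\label{C} The converse is also true when $\al(n)\le8$, with exactly one exception. If $\al(n)=5$ and $n\equiv1$ mod $4$, then Condition K holds but $CP^n$ does not immerse in $\R^{4n-10}$.
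\end{thm}

The exception shows that the hypothesis on $\al(n)$ in Theorem \ref{B} cannot simply be dropped. We have not computed $\al_0$, and we leave undecided which of the two values occurs when $8<\al(n)<\al_0$ and Condition K holds. The three theorems are proved in Sections \ref{secA}, \ref{secB} and \ref{secC}. Section \ref{arith} contains the estimates for $f^m$ that are needed.

We now compare with what was known, following the survey in Davis's paper \cite{D}. The lower bounds in Theorem \ref{A} are classical.

\begin{thm}[\cite{SS}, \cite{May}; see {\cite[1.3]{D}}]\label{SSM} We have $\imm(n)\ge4n-2\al(n)$. For even $n$, one may add $1$ to this bound if $\al(n)\equiv1$ mod $4$, and $2$ if $\al(n)\equiv2,3$ mod $4$.
\end{thm}

Sigrist and Suter \cite{SiS} proved that the first clause of Condition K is necessary. The clause about $c_{l+1}$, and the case $l=\al(n)-1$, are additions to their condition.

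The best general upper bound was $4n-\al(n)$, or one less for odd $n$ (Milgram \cite{Mil}, Mukherjee \cite{Muk}), which leaves a gap of about $\al(n)$. Optimal immersions were known only for $\al(n)\le8$, mainly through Davis and Mahowald \cite{DM}, Crabb \cite{Cr} and Davis \cite{D}. The two theorems of \cite{D} are instances of the sufficiency of Condition K, with $\al(n)=7$ and $\al(n)=3$. Table \ref{table} closes all the gaps with $\al(n)\le8$ in the tables of \cite{D}. Its second row contradicts part of \cite[0.2]{Cr}, whose proof Davis had shown to be invalid \cite[4.1]{D}.

\begin{center}
\begin{minipage}{5.8in}
\begin{tab}\label{table}{\bf The remaining cases with $\al(n)\le8$}
\begin{center}\upshape
\begin{tabular}{cl|l}
$\al(n)$&condition&$\imm(n)$\\ \hline
4&$n\equiv10\ (16)$&$4n-8$\\
5&$n\equiv1\ (4)$&$4n-9$\\
7&$n$ even, $n\not\equiv12\ (16)$&$4n-12$\\
7&$n\equiv12\ (16)$&$4n-11$\\
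8&$n\equiv15\ (16)$, $22\ (32)$, $37\ (64)$ or $132\ (256)$&$4n-16$\\
8&all other $n$&$4n-15$
\end{tabular}
\end{center}
\end{tab}
\end{minipage}
\end{center}
\medskip

From Crabb \cite{Cr0,Cr} we take the description of the obstruction as an Euler class. The idea that divisible binomial coefficients should force obstructions into high Adams filtration is due to Davis and Mahowald \cite{DM1,DM}, who established it $bo$-primarily. We prove it for the sphere spectrum (Proposition \ref{filt}), and prove a similar statement for the attaching maps of stunted complex projective spaces (Proposition \ref{james}). The orders of these maps are the stable James numbers studied in \cite{O,CK}. The vanishing lines of Mahowald \cite{Mah}, Burklund, Hahn and Senger \cite{BHS}, and Chang \cite{Ch} then reduce the problem to $K$-theory.

\section{Proof of Theorem \ref{A}}\label{secA}

\subsection*{The obstruction}
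Let $H$, $Q$ and $L$ be the complex, quaternionic and real Hopf bundles. For a virtual bundle $V$ over a finite CW pair $(B,A)$, let $\G(B,A;V)$ be the spectrum of sections of the fiberwise sphere $S^V$ that are trivial over $A$. It is dual to the Thom spectrum $(B,A)^{-V}$. An actual bundle has an Euler class in $\pi_0\G(B;V)$. If $V$ has even rank $R$, large compared with $\dim B$, put
$$X_d(V)=\G(B\times RP^{R-d-1},B\times RP^0;V\otimes L).$$
Each $c$-cell of $B$ contributes $\Sigma^{1-c}P_d^{R-2}$ to this spectrum. The upper index of the stunted real projective space will not matter, and we omit it. The Euler class of $V\otimes L$ lifts uniquely to $\g_d\in\pi_0X_d(V)$, and restriction $X_d\to X_{d+1}$ sends $\g_d$ to $\g_{d+1}$. By \cite[\S2]{Cr0}, if $\dim B<2d$, then $V$ has geometric dimension at most $d$ if and only if $\g_d=0$. As $X_d$ is 2-power torsion for odd $d$, we may complete everything at 2.

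The stable normal bundle of $CP^n$ is $-(n+1)H$. The stable monoid of antipode-preserving self-equivalences of spheres has finite homotopy groups \cite{BS}. So for sufficiently divisible $k$, the sphere bundle of $kH$ is stably trivialized by an antipode-preserving fiber homotopy equivalence. Such equivalences preserve $\g_d$. We may therefore use $V=NH$, where $N=k-n-1$ and $k$ is divisible by as high a power of 2 as we please. Write $X_d=X_d(NH)$. By Hirsch's theorem, for $d>n$, $CP^n$ immerses in $\R^{2n+d}$ if and only if $\g_d=0$. For $n\ge4$ this covers all $d\ge2n-2\al(n)$.

\subsection*{Weights}
We record Adams filtration with $H\mathbb F_2$-synthetic spectra (\cite{P}, \cite[\S9]{BHS}), using one symbol for a spectrum and its synthetic analogue. Thus there are groups $\pi_{u,s}X$, in \emph{stem} $u$ and \emph{weight} $s$, and an operator $\tau$ lowering weight by 1. We have $\pi_{u,0}X=\pi_uX$, the image of $\pi_{u,s}X$ in it is Adams filtration $s$, and $\pi_{*,*}(X/\tau)$ is the Adams $E_2$-term. A map of Adams filtration $r$ is divisible by $\tau^r$. In particular $2=\tau h$ with $h\in\pi_{0,1}S$. A cofibration that is short exact in mod 2 homology gives a long exact sequence, whose boundary raises weight by 1. This applies to all our filtrations by cells.

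Let $\Lambda$ be the real 4-plane bundle $\operatorname{Hom}_\HH(Q_2,Q_1)$ over $HP^\infty\times HP^\infty$. The key to Theorem \ref{A} is the following result, whose proof we postpone to the end of the section.

\begin{prop}\label{filt} The Euler class of $k\Lambda$ over $HP^p\times HP^{p'}$ has Adams filtration at least $\min\{\nu\binom ki: k-p'\le i\le p\}$.
\end{prop}

Put $p=\lfloor n/2\rfloor$, $a=\al(p)$, $N_1=\lfloor N/2\rfloor$, and
$$d_0=2n-2\al(n)+1=4p-2a+1.$$
Then $N_1$ is 2-adically close to $-(p+1)$, and $NH$ is the pullback of $N_1Q$ from $HP^p$, plus one copy of $H$ if $n$ is even. Since $\al$ is subadditive,
\begin{equation}\label{binom}
\nu\tbinom{N_1}{p-j}=\nu\tbinom{2p-j}p=\al(p)+\al(p-j)-\al(2p-j)\ge a-\al(j),
\end{equation}
with equality for $j=0,1$. The bundle $Q\otimes L$ is pulled back from $\Lambda$ by a map $RP^i\to HP^{\lfloor i/4\rfloor}$. Proposition \ref{filt} therefore shows that $\g_{d_0}$ lifts to weight
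\begin{equation}\label{delta}
a-1-\delta,\qquad\text{where }\ \delta=\max\{\al(j):j\le a/2\}-1.
\end{equation}
The same holds for $\g_{d_0-2}$, with the range $j\le(a+1)/2$ in the definition of $\delta$. For odd $n$ these lifts come from $X_d(N_1Q)$.

We next compute the image in $K$-theory, for odd $d$. Put $t=H-1$ and $\lambda=1-L\otimes\C$. Then $K_0X_d=K(CP^n)\otimes\widetilde K(RP^{2N-d-1})$, and $\lambda$ has order $2^{N-(d+1)/2}$. Since $\lambda^2=2\lambda$ and $t^N=0$, the Euler class is $\pm\frac12(2+t)^N\lambda$. As in (\ref{binom}), the coefficient of $t^{n-j}\lambda$ has valuation at least $N-n-1+\al(n)+j-\al(j)$, with equality for $j=0,1$. Hence
\begin{equation}\label{Kimage}
\g_{d_0}\mapsto0,\qquad\g_{d_0-2}\mapsto(t^{n-1}+t^n)\otimes(\text{the element of order }2).
\end{equation}

\subsection*{Classes near the vanishing line}
Let $S\xrightarrow{\iota}M\xrightarrow{\pr}S^1$ be the mod 2 Moore spectrum, and let $Y=M\w C\eta$. The group $[\Sigma M,M]$ has basis $\iota\bar\eta$, $\tilde\eta\pr$, with sum $\eta\w M$, and is detected by $\Sq^2$. The \emph{depth} of a class in $\pi_{u,s}M$ or $\pi_{u,s}Y$ is $u/2-s$. Let $\mu$ denote Adams's element in any stem $8i+1$ \cite{J4}. We use the following known facts.

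\begin{enumerate}
\item[(V1)] $\pi_{u,s}S=0$ if $u>0$ and $s>(u+3)/2$ \cite{Ad}.

\item[(V2)] The map $\pi_{*,*}M\to\pi_{*,*}(bo\w M)$ is onto, and its target has no $\tau$-torsion. Call its kernel $I_{u,s}$. Let $u$ be even, with depth at most 1 and $(u,s)\ne(6,2)$. Then $I_{u,s}=0$ unless the depth is 1, $u\ge8$ and $u\equiv0,2$ mod 8. In that case $I_{u,s}=\Z/2$. It is the image of $I_{u-1,s-1}$ under $\eta$, and also under $\iota\bar\eta$ if $u\equiv0$, or $\tilde\eta\pr$ if $u\equiv2$. These are the two lightning flashes at the top of the chart for $M$ \cite{Mah}. They start from $\epsilon\in\langle\eta,2,\nu^2\rangle$ and repeat by Adams periodicity \cite{Ad}.

\item[(V3)] If $u\ge25$ and $s\ge u/5+5$, then the $\tau$-power torsion of $\pi_{u,s}M$ is killed by $\tau^3$, and the image of $\pi_{u,s}M$ in $\pi_uM$ has filtration at least $(u-3)/2$ \cite{Ch}. If $u\ge15$ and $s\ge(u+13)/5$, then a $K(1)$-locally trivial class in $\pi_{u,s}Y$ is killed by $\tau$ \cite[14.1]{BHS}.

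\item[(V4)] Let $d$ be odd. The Adams spectral sequence of $bo\w P_d$ collapses, and $bo_{4i+1}P_d$ injects into $K$-theory. If $u=4i-1-d\ge0$, then $bo_{4i-1}P_d$ is cyclic. For $u\equiv0,6$ mod 8 it has order $2^{u/2+1}$ and injects into $K$-theory. For $u\equiv2,4$ mod 8 it has order $2^{u/2+2}$, and the kernel has order 2. This kernel is generated by a class $\omega\in\pi_{u,u/2+1}M$ on the bottom two cells, with $\omega=\iota\eta\mu$ if $u\equiv2$ and $\pr\omega=\eta^2\mu$ if $u\equiv4$. See \cite{D74,DM1}.
\end{enumerate}
The bidegree $(6,2)$, which contains $\nu^2$, is excluded from the next two lemmas. It will not occur in their applications.

\begin{lem}\label{Ylem} Let $X'\to X\to X''$ be a synthetic cofibration in which $X''$ is a wedge of even suspensions of $Y$, possibly shifted in weight. Suppose $x\in\pi_{0,s}X$ vanishes in $K$-theory. If its components in $X''$ have depth at most $1$, then $x$ lifts to $X'$. If those of larger depth lie in the range of {\rm(V3)}, then $\tau x$ lifts. The lift vanishes in $K$-theory.
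\end{lem}
\begin{proof} The groups $bo_*Y=\mathbb F_2[v_1]$ and $KO_*Y$ lie in even degrees and inject into $K_*Y$. So in even stems $\pi_*L_{K(1)}Y$ injects into $K_*Y$. By (V2) and the cofibration $\Sigma M\to M\to Y$, so do the groups $\pi_{u,s}Y$ of depth at most 1. Now use (V3). The last assertion holds because $K_1X''=0$.
\end{proof}

\begin{lem}\label{Plem} Let $d$ be odd, and let $X$ be $X_d(N_1Q)$ or $\Sigma^{1-4p}P_d$. Filter it by skeleta, with layers that are wedges of copies of $\Sigma^{-u}M$, $u$ even. Suppose $x\in\pi_{0,s}X$ vanishes in $bo_0X$. If exactly $k$ layers have depth $u/2-s\ge2$, and $(u,s-3k+3)$ is in the range of {\rm(V3)} for each of them, then $\tau^{3k}x=0$.
\end{lem}
\begin{proof} The spectrum $bo\w X$ is a wedge of suspensions of $bo\w P_d$, so it has no $\tau$-torsion in stem 0. Hence $x$ lifts to $I\otimes X$, where $I$ is the synthetic fiber of $S\to bo$. Note that $\pi_{u,s}(I\otimes M)=I_{u,s}$.

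The action of $\Sq^2$ shows that each $\Sigma^{2-u}M$ is attached to just one summand of the next layer down, namely the $\Sigma^{-u}M$ in the same copy of $P_d$. The attaching map is $\iota\bar\eta$ if $u\equiv0$ mod 4, and $\tilde\eta\pr$ otherwise. By (V2), a class of depth at most 1 in $I_{u,s}$ is therefore a boundary from the layer above. By (V3), $\tau^3$ times a class of larger depth is a $\tau$-power multiple of a class in $I_{u,u/2-1}$, so it too is a boundary. Subtracting boundaries, we push $x$ down through all the layers, multiplying by $\tau^3$ at each of the last $k$.
\end{proof}

\begin{prop}\label{vanish} The lift (\ref{delta}) of $\g_{d_0}$ becomes zero after multiplication by $\tau^{O(\delta)}$, unless $n$ is even and $\al(n)\equiv2,3$ mod $4$. In that case it becomes a multiple of $\omega$ on the bottom cells of $\Sigma^{1-2n}P_{d_0}$. No power of $\tau$ is needed if $\delta\le1$. If $n$ is odd and $a\equiv0$ mod $4$, the vanishing already takes place in $X_{d_0}(N_1Q)$.
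\end{prop}
\begin{proof} The quotient of $X_{d_0}$ by $\Sigma^{1-2n}P_{d_0}$ is built from even suspensions of $Y$, apart from cells of dimension greater than 1. Indeed, $N\equiv n+1$ mod 2, so $\Sq^2$ pairs the cells of $CP^n$ of dimensions $2n-4i$ and $2n-4i+2$. We group these copies of $Y$ into layers by the dimension of their bottom cells.

Let $n$ be even. The bottom cell of $X_{d_0}$ has dimension $2-2a$, so our class has depth $\delta$ there. By (\ref{Kimage}) and Lemma \ref{Ylem}, after multiplication by $\tau^{\max(0,\delta-2)}$ it lifts to a class in $\Sigma^{1-2n}P_{d_0}$ that vanishes in $K$-theory. By (V4) it also vanishes in $bo$, after a multiple of $\omega$ is subtracted if $a\equiv2,3$ mod 4. Now apply Lemma \ref{Plem}.

Let $n$ be odd. We work first in $X_{d_0}(N_1Q)$, whose bottom cell also has dimension $2-2a$. The $bo$-Euler class of $\Lambda$ is $X-Z$, where $X=Q_1-\HH$ and $Z=Q_2-\HH$. So the component of $\g_d$ in $bo_{4(p-j)-1}P_d$ is
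\begin{equation}\label{boimage}\tbinom{N_1}{p-j}\text{ times a generator.}\end{equation}
For $d=d_0$ this group has order at most $2^{a-2j+1}$. By (\ref{binom}), the component vanishes for $j\ge1$, and for $j=0$ it is zero or, if $a\equiv2,3$ mod 4, the image of $\omega$. By Lemma \ref{Plem} it remains to show that $\omega$ pulls back to zero over $CP^n$. The pullback has weight $a$ and vanishes in $K$-theory, and the bottom cell of $X_{d_0}$ has dimension $-2a$. So all depths are at most 0, and the class lifts to $\Sigma^{1-2n}P_{d_0}$ by Lemma \ref{Ylem}. There it vanishes in $bo$ by (V4), and hence is zero by (V2).

Finally we check the ranges. If $\delta=1$, then $a\ge6$, so the weight is at least 4. If $\delta\ge2$, then $a\ge2^{\delta+2}-2$, and (V3) is used only in weights at least
$$a+13-8\delta\ \ge\ \max\{11,\,(2a-2)/5+5\}.$$
The stems in which it is used lie between 26 and $2a-2$.
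\end{proof}

The same proof applies to the image in $X_{d_0}$ of our lift of $\g_{d_0-2}$, provided that $a$ is large or $a=8$. This will be used later.

\begin{proof}[Proof of Theorem \ref{A}] Proposition \ref{vanish} gives $\g_{d_0}=0$, except for even $n$ with $\al(n)\equiv2,3$ mod 4. In those two cases $\omega$ maps to zero in $P_{d_0+1}$ and in $P_{d_0+2}$, respectively. This gives the upper bounds, and Theorem \ref{SSM} gives the lower bounds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{filt}] Let $B=HP^p\times HP^{p'}$, and let $X,Z$ now denote the generators of its mod 2 cohomology. For a monomial ideal $J$, the cells corresponding to monomials outside $J$ form a subcomplex $B_J$. The homology of $\G(J)=\G(B,B_J;V)$ is $J$ times a Thom class. The product of cellular approximations to the diagonals of the two factors sends $B_{JJ'}$ into $B_J\times B\cup B\times B_{J'}$. So we have pairings $\G(J)\w\G(J')\to\G(JJ')$, in which the bundles are added. They are strictly natural in $J$ and $J'$, and induce the cup product.

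Let $F^s$ be the lax monoidal Adams tower, with $\pi_uF^s=\pi_{u,s}$. For a chain of monomial ideals $J_\bullet=(J_0\subset J_1\subset\cdots)$, with $J_i=0$ for $i<0$, put
$$R^r(J_\bullet)=\operatorname*{hocolim}_{s-i\ge r}F^s\G(J_i).$$
This is the total filtration of a bifiltered spectrum. It is therefore compatible with pairings, and
$$\pi_0\gr^0R(J_\bullet)=\bigoplus_i\Ext^{i,i}(J_i/J_{i-1})$$
with the usual products. Here $\Ext$ is that of comodules over the dual Steenrod algebra, twisted by the Thom class.

Say that a class \emph{belongs to} $J_\bullet$ if it lifts to $\pi_0R^0(J_\bullet)$. If $J_{s-1}=0$, such a class has Adams filtration at least $s$. A product of classes belonging to $J_\bullet$ and $J'_\bullet$ belongs to the chain $\sum_{i+j=s}J_iJ'_j$.

Let $w$ be the Euler class of $\Lambda$. We claim that $w^{2^e}$ belongs to the chain
$$J^e_i=(X^{2^{e-i}},Z^{2^{e-i}})^{2^i}\quad(i\le e),\qquad J^e_i=J^e_e\quad(i>e).$$
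For $e=0$ this holds because $w$ vanishes at the base point. Given a lift of $w^{2^e}$, let $\sum w_i$ be its image in $\gr^0$. Its square lies in $\pi_0R^0(E_\bullet)$, where $E_i=(J_i^e)^2=J^{e+1}_{i+1}$, and has image $\sum w_iw_j$. If $i,j>0$, then $J^e_iJ^e_j\subset E_{i+j-1}$, so $w_iw_j=0$. For $i>0$ we have $w_0w_i+w_iw_0=0$ by commutativity of the product in $\Ext$. There remains
$$w_0^2=X^{2^{e+1}}+Z^{2^{e+1}}\in\Ext^{0,0}(J_0^{e+1}).$$
Now $R^0(J^{e+1}_\bullet)$ is the pullback of $R^0(E_\bullet)\to\gr^0R(E_\bullet)\leftarrow\gr^0\G(J_0^{e+1})$, since its quotient by $R^1(E_\bullet)$ is $\gr^0\G(J^{e+1}_0)$. This proves the claim.

The ideal $J^e_s$ is generated by the $X^iZ^{2^e-i}$ with $\nu\binom{2^e}i\le s$. Multiply over the powers $2^e$ in the binary expansion of $k$. If $i=\sum i_e$, then
$$\sum\nu\tbinom{2^e}{i_e}=\sum\big(\al(i_e)+\al(2^e-i_e)\big)-\al(k)\ge\al(i)+\al(k-i)-\al(k)=\nu\tbinom ki.$$
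So $w^k$ belongs to the chain whose $s$th ideal is generated by the $X^iZ^{k-i}$ with $\nu\binom ki\le s$. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{secB}

For any integer $m$ let
$$W_m=\G(CP^l;m(\C-H)),\qquad W_m^i=\G(CP^l,CP^{i-1};m(\C-H)).$$
Thus $W_m$ is dual to $\Sigma^{-2m}CP_m^{m+l}$ and has cells in dimensions $0,-2,\dots,-2l$. Let $\phi_m\in\pi_{-1}W^1_m$ be the attaching map of the 0-cell. As a boundary, it has a canonical lift $\tilde\phi_m$ of weight 1.

We have $\pi_{-1}W_m^1=\pi_0(W_m^1;\Q/\Z)$. Its Hurewicz maps to $K$ and $KO$ are the invariants $e_\C$ and $e_\R$. The Thom isomorphism identifies $K_0W_m$ with $K(CP^l)$, and the rational Thom class with $f^m$. So, with a suitable choice of sign,
$$e_\C(\phi_m)=f^m-1\in\widetilde K(CP^l)\otimes\Q/\Z.$$
Let $\mathcal J=L_{K(1)}S$, the fiber of $\psi^3-1$ on $KO$.

Fix a small constant $\varepsilon_0>0$, to be specified in the proof of Lemma \ref{detect}. Call a class in $\pi_{-1}W^1_m$ \emph{high} if it has a lift of weight at least $0.65\,l$ that is killed by $h^b$ for some $b\le\varepsilon_0l$. The high classes form a subgroup. By (V1), every class of filtration at least $(1-\varepsilon_0)l+3$ is high. The next two statements hold for all $l$ beyond a bound that does not depend on $m$.

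\begin{prop}\label{james} If $2^Ef^m$ is $2$-integral through degree $l-2$, then $2^E\phi_m$ is high.
\end{prop}

\begin{lem}\label{detect} Let $m+l$ be odd, and let $\theta$ be high with $e_\C(\theta)=0$. If $l\equiv0,3$ mod $4$, then $\theta=0$. If $l\equiv2$ mod $4$, then $\theta$ is $0$ or $\eta^2\mu$ on the bottom cell. If $l\equiv1$ mod $4$ and $\theta$ vanishes in $\mathcal J$-homology, then $\theta=0$.
\end{lem}

We deduce the theorem first.

\begin{proof}[Proof of Theorem \ref{B}] Put $d=2n-2l$, $m=2n+1-l$, and $\xi=NH-(N-d/2)\C$. Then
$$\G(CP^n,CP^{n-l-1};\xi)=W_{d/2-N}\simeq W_m.$$
The last equivalence changes Thom classes only by a series that is 2-adically as close to 1 as we please. We drop the subscript $m$.

Let $X'_d$ be the part of $X_d$ consisting of sections trivial over $CP^{n-l}$. There is a cofibration
$$\Sigma W^1\to X'_d\to X'_{d+1}\xrightarrow{\ \partial\ }\Sigma^2W^1,$$
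and a similar one for $X_d$. Since $X_{d+1}/X'_{d+1}$ is 1-connected,
\begin{equation}\label{ker}
\ker(\pi_{-1}W^1\to\pi_0X_d)=\langle\phi\rangle+\partial\pi_1X'_{d+1}.
\end{equation}
If $\xi\otimes L-\xi$ is orientable for a ring spectrum, then $\partial$ becomes null after smashing with it. Indeed, the Thom isomorphism replaces $X'_d$ by $W^1\w\Sigma P_0$, and the bottom cell of $P_0$ splits off. This applies to $K$, and it applies to $KO$ when $4\mid d$. In particular, $e_\C$ vanishes on the image of $\partial$, and so does $e_\R$ when $4\mid d$.

\smallskip\noindent\emph{The case $l=\al(n)-1$.}
Here $l\equiv2$ mod 4 and $d=d_0+1\equiv0$ mod 4. By Theorem \ref{SSM} and Proposition \ref{vanish}, $\g_{d_0}=\omega$. So $\g_d$ is the image of the class $\bar\g\in\pi_{-1}W^1$ given by $\eta^2\mu$ on the bottom cell.

The $KO$-fundamental class of the spin manifold $CP^{2n+1}$ gives a map $W\to\Sigma^{-2l}KO$, which is the unit on the bottom cell. Composing it with $e_\R$ gives a homomorphism $\pi_{-1}W^1\to\Q/2\Z$. This sends $\bar\g$ to 1 by \cite{J4}. It sends $\phi$ to $\pm A$, where, substituting $t=e^x-1$ in a residue,
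$$A=[x^l]\Big(\frac{x/2}{\sinh(x/2)}\Big)^{2n+2}=[t^l]\,f^m(1+t)^n=\sum_i\tbinom n{l-i}c_i.$$
If $\g_d=0$, then by (\ref{ker}) there is an integer $e$ such that $ec_i$ is integral for $i\le l$ and $eA$ is odd. This is Condition K. Conversely, for such an $e$ the class $e\phi$ is high and nonzero, and has $e_\C=0$. By Lemma \ref{detect} it equals $\bar\g$, so $\g_d=0$.

\smallskip\noindent\emph{The case $l=\al(n)$.}
Here $d=d_0-1$ and $\g_{d+1}=0$. The fiber of $X_{d-1}\to X_{d+1}$ is $\G(CP^n;\xi)\w M$, because $-1$ is homotopic to the identity on a complex bundle. By (\ref{Kimage}), $\g_{d-1}$ comes from a class in $\pi_0(W^1\w M)$ whose $K$-theory image is $t^{l-1}+t^l$. Its Bockstein $\bar\g\in\pi_{-1}W^1$ maps to $\g_d$, and
$$e_\C(\bar\g)=\tfrac12(t^{l-1}+t^l).$$
By Proposition \ref{vanish} and the remark after it, for large $l$ this construction can be made in weight $l-O(\log l)$. So $\bar\g$ is high.

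Put $\theta=\bar\g-e\phi$. The first clause of Condition K says exactly that $e_\C(\theta)=0$ for some integer $e$, and then $\nu(e)=-\nu(c_l)-1$. By (\ref{ker}) this clause is necessary. When it holds and $l$ is large, $\theta$ is high by Proposition \ref{james}. If $l\equiv0,3$ mod 4, then $\theta=0$, and so $\g_d=0$. If $l\equiv2$ mod 4, then $n$ is odd and $d\equiv2$ mod 4. In this case $\eta$ on the bottom cell of $P_d$ is divisible by 2, so $\eta^2\mu$ maps to zero, and again $\g_d=0$.

There remains $l=2k+1$ with $k$ even, where $n$ is odd and $a=2k$. By the last sentence of Proposition \ref{vanish}, $\bar\g$ may be constructed over $HP^p$. Since $m$ is even, $\phi$ is also defined there. Both lie in $\pi_{-1}W^1_\HH$, where $W^1_\HH=\G(HP^k,HP^0;\frac m2(\HH-Q))$.

Put $T=H+H^{-1}-2$. Then $KO_0W^1_\HH$ has basis $2T,T^2,2T^3,\dots,T^k$, while $KO_0W^1$ is the ideal $(T)$ in $\Z_2[T]/(2T^{k+1},T^{k+2})$ \cite{F}. The operation $\psi^3$ acts by
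\begin{equation}\label{Psi}\Psi P(T)=(1+T/3)^mP(T(3+T)^2).\end{equation}
The torsion class $T^{k+1}$, which comes from the bottom cell, is not in the image of $\Psi-1$. This is because $\Psi-1$ kills it and is injective modulo torsion.

By (\ref{binom}), (\ref{boimage}) and (V4), the component of $\g_{d-1}$ in $bo_{4(p-j)-1}P_{d-1}$ has order 2 for $j=0,1$ and is zero for $j\ge2$. Hence, in $W^1_\HH$,
\begin{equation}\label{eR}e_\R(\bar\g)=\tfrac12T^k+T^{k-1}.\end{equation}
Also $e_\R(\phi)=G-1$, where $G=\sum G_iT^i=(1+t)^{m/2}f^m$ satisfies $\Psi G=G$. So $e_\R(\theta)$ is represented by
$$P=\tfrac12T^k+T^{k-1}-e\sum_{i=1}^kG_iT^i.$$
Assume $e_\C(\theta)=0$, so that $P$ has integer coefficients. The image of $\theta$ in $\mathcal J_{-1}W^1_\HH$ is represented by $(\Psi-1)P$ truncated after $T^k$. Its image in $\mathcal J_{-1}W^1$ is therefore $\kappa(P)T^{k+1}$, where $\kappa(P)=[T^{k+1}]\Psi P$.

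Since $m+2k=2n$, formula (\ref{Psi}) shows that $\kappa(T^k/2)$ is odd, while $\kappa(T^{k-1})$ and $\kappa(1)$ are even. From $\Psi G=G$ we get $\kappa(\sum_{i\le k}G_iT^i)=(1-9^{k+1})G_{k+1}$. Thus $\theta$ vanishes in $\mathcal J$-homology if and only if $8eG_{k+1}$ is odd. As $2e(c_{l+1}-G_{k+1})$ is integral, this says that $\nu(c_{l+1})=\nu(c_l)-2$. Sufficiency now follows from Lemma \ref{detect}.

For necessity we show that $\partial z$ vanishes in $\mathcal J$-homology for every $z\in\pi_1X'_{d+1}$. The spectrum $X'_{d+1}$ is built from $\Sigma^{1-2n}P_{d+1}$ and even suspensions of $Y$. So $bo_1X'_{d+1}$ is a quotient of $bo_{2n}P_{d+1}=\Z/2$, which is generated by $\mu$ on the bottom cell. That homotopy class lifts to $P_d$, as $d$ is even. We may therefore assume that $z$ vanishes in $KO$. Then its image in $\mathcal J$ comes from $KO_2X'_{d+1}$, on which $\partial$ is zero.
\end{proof}

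\begin{proof}[Proof of Lemma \ref{detect}] The class $\theta$ is the Bockstein of a class $y$ in stem 0 of $W^1\otimes S/h^b$, and $y$ vanishes in $K$-theory. Filter $S/h^b$ by $b$ shifted copies of $M=S/h$. On each copy, $y$ has weight at least $0.65\,l$. Since $m+l$ is odd, the cells of $W^1$ above the bottom one pair off into copies of $C\eta$. A leftover cell of dimension $-2$ is harmless by (V1).

Apply Lemma \ref{Ylem}. Pairs in stems at most $1.3\,l$ cost nothing. The other copies of $Y$ form a rectangular array with $b$ rows and at most $0.175\,l+1$ columns, and we treat them one diagonal at a time. If $\varepsilon_0\le0.01$, the weights stay above $0.46\,l$, which is within the range of (V3). So $y$ comes from a class of weight at least $0.46\,l$ in stem $2l$ of $S/h^b$.

Apply \cite[13.11]{BHS} inductively to the cofibrations $S/h\to S/h^b\to S/h^{b-1}$, in which the first term is shifted in weight. The formulas given there show that $S/h^b$ has a $v_1$-banded vanishing line of slope $1/5$ whose other parameters are $O(b)$. That is, in stems $u\ge O(b)$, a class of filtration at least $u/5+O(b)$ has filtration at least $u/2-O(b)$. Choose $\varepsilon_0$ so that these terms are at most $l/20$. Then $\theta$ comes from a class $\beta\in\pi_{2l-1}S$ of filtration at least $0.9\,l$ on the bottom cell, with $e_\C(\beta)=0$.

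A nonzero $K(1)$-locally trivial class in $\pi_uS$ has filtration at most $3u/10+O(\log u)$ (\cite{DM2}, \cite[Appendix B]{BHS}). So $\beta$ is determined by its image in $\pi_{2l-1}\mathcal J$. By \cite{J4}, the kernel of $e_\C$ on that group is zero if $l\equiv0,3$ mod 4, and is generated by $\eta^2\mu$ if $l\equiv2$. If $l\equiv1$, it is the image of $KO_{2l}=\Z/2$, which maps to the nonzero class $T^{k+1}$ discussed after (\ref{Psi}).
\end{proof}

To prove Proposition \ref{james}, define $q$ by $2^{q-1}\le l<2^q$. Say that $(m,E,r)$ \emph{holds} if $h^E\tilde\phi_m$ is divisible by $\tau^r$. In that case $2^E\phi_m$ has filtration at least $E+r+1$.

\begin{lem}\label{rules} $(a)$ If $m'\equiv m$ mod $2^{q+r}$, there is a map $\chi:W^1_m\to W^1_{m'}/\tau^r$ sending $\tilde\phi_m$ to $\tilde\phi_{m'}$. In particular, $(m,E,r)$ implies $(m',E,r)$.

$(b)$ Let $m\ge1$. Squaring the homogeneous coordinates of $CP_m^{m+l}$ induces a self-map of $W^1_m$ that multiplies $\phi_m$ by $2^m$, and whose restriction $W^i_m\to W^1_m$ has filtration at least $m+i$. Moreover, $(m,E,r)$ implies $(m,E+m,r+\max(1,E+r))$.
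\end{lem}
\begin{proof} (a) Choose $k>0$ with $-2k$ sufficiently close to $m'-m$ 2-adically. Then $\nu\binom ki\ge r$ for $1\le i\le l/2$. By Proposition \ref{filt}, the Euler class of $k\Lambda$ over $HP^{\lfloor l/2\rfloor}\times HP^k$ vanishes mod $\tau^r$ on $HP^{\lfloor l/2\rfloor}\times HP^{k-1}$. So it lifts mod $\tau^r$ to $\G(HP^{\lfloor l/2\rfloor};k(Q-\HH))$. The lift has odd degree at the base point, because the coefficient of $Z^k$ is 1. Pulling back to $CP^l$ and rescaling, we get a class of degree 1 in $\pi_{0,0}(W_{m'-m}/\tau^r)$. Let $\chi$ be multiplication by this class.

(b) Let $\sigma:S^H\to S^{H^{\otimes2}}$ be fiberwise squaring. It has degree 2, so $\sigma=\tau\tilde\sigma$. Squaring the coordinates of $CP_m^{m+l}=(CP^l)^{mH}$ induces $\sigma^m\rho$ on $W_m$, where $\rho$ is pullback along the squaring map of $CP^l$. The same description of $CP^l/CP^{i-1}=(CP^{l-i})^{iH}$ shows that $\rho$ has filtration at least $i$ on $W^i_m$. By naturality of the boundary, $\tilde\sigma^m\rho\tilde\phi_m=h^m\tilde\phi_m$.

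Suppose $h^E\tilde\phi_m=\tau^r\theta$. By (V1), $\theta$ lifts to $W_m^i$ with $i=\max(1,E+r)$. Hence $h^{E+m}\tilde\phi_m=\tau^r\tilde\sigma^m\rho\theta$ is divisible by $\tau^{r+i}$.
\end{proof}

In the last step, if $h^b\theta=0$ with $b\ge1$, then $h^b$ also kills the lift of $\theta$. Indeed, $h^b$ times the lift comes from $\pi_{0,E+r+b}(W^1_m/W^i_m)$, which is zero by (V1). So the new quotient by $\tau^{r+i}$ is again killed by $h^b$.

For $m\ge1$, let $g_m$ be the concave piecewise linear function on $[0,\infty)$ with vertices $g_m(m(2^j-1))=jm$, $j\ge0$. The following two estimates are proved in Section \ref{arith}. Their implied constants are absolute.

\begin{lem}\label{newton} Let $m\ge1$. The coefficient of $t^i$ in $f^m$ has valuation at least $-g_m(i)$, with equality at the vertices. Suppose $2^Ef^m$ is integral through degree $i$. Then $E\ge g_m(i)-O(\log2m)$, and $2^{E-m}f^m$ is integral through degree $i/2-O(m)$.
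\end{lem}

\begin{lem}\label{perturb} Let $m_0$ be the least nonnegative residue of $m$ mod $2^q$, and let $v=\nu(m-m_0)$. If $2^Ef^m$ is integral through degree $l-2$, then $E+v\ge l-O(q)$, and $2^Ef^{m_0}$ is integral through degree $l-O(q)$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{james}] Use the notation of Lemma \ref{perturb}. If $m_0=0$, then $\tilde\phi_{m_0}=0$, so $(m,E,v-q)$ holds and we are done.

Let $m_0\ge1$ and $w=g_{m_0}^{-1}(E)$. Each use of Lemma \ref{rules}(b) takes $E+r$ to at least $2(E+r)+m_0$. Starting from $r=0$ and the residue of $E$ mod $m_0$, we find that $(m_0,E,w-E)$ holds. By Lemma \ref{rules}(a), $2^E\phi_m$ has filtration at least $\min(w,E+v-q)$. The slope of $g_{m_0}$ on $[0,l]$ is at least $m_0/(m_0+l)$. So Lemmas \ref{newton} and \ref{perturb} give
$$w\ge l-O(q)-O\big(l\log(2m_0)/m_0\big).$$
This finishes the proof if $m_0$ exceeds a constant depending on $\varepsilon_0$. It also does so if $w\ge l$.

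We may thus assume that $m_0$ is bounded and $w<l$. Then $E=O(q)$ and $v\ge l-O(q)$. Work first with $\phi=\phi_{m_0}$. The iteration above and (V1) show that $h^b\tilde\phi=0$ for some $b=O(q)$. By the remark after Lemma \ref{rules}, $h^b$ kills all the lifts that the iteration produces.

Put $j=\lfloor E/m_0\rfloor$. The vertex $m_0(2^{j+1}-1)$ gives a nonintegral coefficient of $2^Ef^{m_0}$, so it exceeds $l-O(q)$. Hence $g_{m_0}^{-1}(E-2m_0)\ge l/8-O(q)$. So $2^{E-2m_0}\phi$ has a lift of weight $l/8-O(q)$ that is killed by $h^b$. We improve on this with the following step.

\smallskip
\emph{Suppose $2^{E'}\phi$ has a lift of weight $s$ killed by $h^b$, where $l/10\le s\le l/2$, and $2^{E'}f^{m_0}$ is integral through degree $1.6\,s$. Then $2^{E'+m_0}\phi$ has such a lift of weight $2.3\,s-O(q)$.}
\smallskip

To see this, choose $i$ with $1.6\,s-2\le i\le1.6\,s$ and $m_0+i$ even. Write the lift as the Bockstein of a class $y$ on $W^1\otimes S/h^b$. The cells of $W^1/W^{i+1}$ pair off from the bottom, and $y$ vanishes in its $K$-theory. As in the proof of Lemma \ref{detect}, Lemma \ref{Ylem} lifts $y$ to $W^{i+1}\otimes S/h^b$ at a cost of $0.3\,s+O(q)$ in weight. This is within the range of (V3), since $0.7>3.2/5$. Now take the Bockstein and apply the map of Lemma \ref{rules}(b), which adds more than $i$ to the weight.

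By Lemma \ref{newton}, $2^{E-2m_0}f^{m_0}$ and $2^{E-m_0}f^{m_0}$ are integral through degrees $l/4-O(q)$ and $l/2-O(q)$. So the step can be made twice. Since $2.3^2/8>0.66$, we obtain $2^E\phi_{m_0}=\tau^s\theta_0$ with $s=\lceil0.65\,l\rceil$ and $h^b\theta_0=0$.

If $m\ne m_0$, apply Lemma \ref{rules}(a) with $r=v-q$. It gives $2^E\phi_m\equiv\tau^s\chi\theta_0$ mod $\tau^r$. Hence $2^E\phi_m=\tau^s\theta$ for some $\theta\equiv\chi\theta_0$ mod $\tau^{r-s}$. Then $h^b\theta$ is divisible by $\tau^{r-s}$. Since $r\ge l-O(q)$, (V1) shows that $\theta$ is killed by $h^{O(q)}$.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{secC}

We keep the notation of the proof of Theorem \ref{B}.

\subsection*{The immersions}
The invariant $e_\C$ is injective on $\pi_1S$, and on $\pi_uC\eta$ for $u=3,5,9,13$. Indeed, the tables in \cite{T} and the cofibration defining $C\eta$ show that the latter groups inject into $\mathcal J_uC\eta$. (For $u=9$, note that $\nu^3$ and $\eta\epsilon$ are multiples of $\eta$.) Moreover $KO_*C\eta$ is torsion-free, even, and a direct summand of $K_*C\eta$.

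It follows that, for $l=2,3,4,6,8$, every $\theta\in\pi_{-1}W^1$ with $e_\C(\theta)=0$ comes from a class $\beta\in\pi_{2l-1}S$ with $e_\C(\beta)=0$. If $l\ne8$, then $\pi_{2l-1}S$ injects into $\pi_{2l-1}\mathcal J$. So the conclusion of Lemma \ref{detect} holds without any hypothesis on filtration, and the proof of Theorem \ref{B} applies.

For $l=8$ we must consider $\beta=\eta\kappa$, where $\kappa\in\pi_{14}S$ is Toda's class of order 2. If $n$ is odd, then $d\equiv2$ mod 4, and $\eta\kappa$ maps to zero in $P_d$ just as $\eta^2\mu$ did.

If $n$ is even, then by \cite[\S5]{D} Condition K leaves two cases. Either $n\equiv22$ mod 32 and $\nu(e)=5$, or $n\equiv132$ mod 256 and $\nu(e)=2$. In the first case $e\phi$ has filtration at least 6. In the second, $m\equiv1$ mod 256, and Lemma \ref{rules} gives successively $(1,1,1)$, $(1,2,3)$ and $(m,2,3)$. So again the filtration is at least 6. The same is true of $\bar\g$, by Proposition \ref{vanish} with $a=8$ and $\delta=1$. In the first part of the proof of Lemma \ref{detect} all depths are now at most 1, so $\beta$ has filtration at least 6. Since $\eta\kappa$ has filtration 5, $\beta=0$.

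For $l=7$, and for $l=5$ with $n\equiv3$ mod 4, the immersion exists whenever the Sigrist--Suter clause holds, by \cite{Cr} and \cite{D}. See the table for odd $n$ in \cite[\S1]{D}.

To obtain Table \ref{table}, it remains to evaluate Condition K for even $n$ with $\al(n)=7$, where $m=2n-5$. The valuations of the $c_i$ are listed in \cite[\S5]{D}. Their minimum for $i\le6$ is attained only at $i=6$ if $m\equiv7$ mod 8 or $m\equiv11$ mod 16. It is attained at $i=5$ and 6 if $m\equiv3$ mod 32, and only at $i=5$ if $m\equiv19$ mod 32. Since $n$ is even, Condition K fails just in the last case, which is $n\equiv12$ mod 16.

\subsection*{The exception}
Let $\al(n)=5$ and $n\equiv1$ mod 4, so that $m\equiv6$ mod 8 and $8\mid d$. Since $2^ic_i\equiv\binom mi$ mod 2, we have $\nu(c_4)=-4$ and $\nu(c_6)=-6$. Since $(1+t)^{m/2}f^m$ is a series in $T=t^2/(1+t)$ and $m/2$ is odd, also $\nu(c_5)=-4$. Thus Condition K holds.

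Suppose that $\g_d=0$. By (\ref{ker}), some $\theta=\bar\g-e\phi$ lies in the image of $\partial$. Then $e_\C(\theta)=0$, so $\nu(e)=3$. Put $x=c_1(H)$ and $z=c_1(L\otimes\C)$. The total Chern class of $\xi\otimes L-\xi$ is
$$\big(1+z/(1+x)\big)^N(1+z)^{d/2-N}.$$
Since $2z=0$, $N$ is even and $8\mid d$, the first two Chern classes vanish. So this bundle is $MO\langle8\rangle$-orientable, and $\theta$ vanishes in $MO\langle8\rangle$-homology. We shall show that it does not.

Regard $\theta$ first as a stable map $HP_{m/2+1}^{m/2+2}\to S^{2m+1}$. On the bottom cell $S^{2m+4}$, the class $e\phi$ is zero, and $\bar\g$ is $\eta^3$ by (\ref{eR}). Since $\eta\nu=0$, the map $\eta$ extends to $\hat\eta:HP_{m/2+1}^{m/2+2}\to S^{2m+3}$. The difference $\theta-\eta^2\hat\eta$ comes from $\pi_7S$ and has $e_\C=0$. Hence $\theta=\eta^2\hat\eta$.

Now pull back to $C_1$, where $C_i=CP_{m+i}^{m+5}$. The connecting map $\zeta_0:C_2\to S^{2m+3}$ of the cofibration $S^{2m+2}\to C_1\to C_2$ is null on $C_1$. On the bottom cell of $C_2$ it is $\eta$, because $m+1$ is odd. So $\hat\eta-\zeta_0$ factors through a map $\zeta:C_3\to S^{2m+3}$, and $\theta=\eta^2\zeta$ on $C_1$. We have $\Sq^4x^{m+1}\ne0$, whereas the restriction of $\hat\eta$ to $CP_{m+2}^{m+3}$ factors through $S^{2m+4}$. So $\zeta$ is an odd multiple of $\nu$ on the bottom cell of $C_3$.

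Since $8\mid m+2$, $C_3$ is 2-locally a suspension of $CP^3$, which is stably $S^2\cup_\eta e^4\cup_{2\nu}e^6$. Thus $\eta\zeta$ factors through the wedge of the top two cells, with components in $\pi_6S$ and in
$$\langle\eta,\nu,2\nu\rangle\subset\{\epsilon,\ \epsilon+\eta\sigma\}$$
\cite{T}, where $\sigma$ now denotes the Hopf map. As $\eta\pi_6S=0$, the class $\theta$ is $\eta\epsilon$ or $\eta\epsilon+\eta^2\sigma$ on the top cell of $C_1$.

The groups $\pi_uMO\langle8\rangle$ agree with $\pi_uS$ for $u\le6$. In $\pi_*MO\langle8\rangle$ we have $\sigma=0$ and $\eta\epsilon\ne0$ \cite{G}. So $\theta$ can vanish only if $\eta\epsilon$ is the composite of the attaching map of the top cell with a class in $MO\langle8\rangle^{2m}(CP_{m+1}^{m+4})$. Any such class vanishes on the bottom cell because $\eta^3\ne0$, and on the next cell because $\pi_4=0$. It therefore comes from $CP_{m+3}^{m+4}$. The composite then lies in $2\nu\cdot\pi_6MO\langle8\rangle=0$. This contradiction proves Theorem \ref{C}.\qed

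\section{Estimates for the powers of $\log(1+t)/t$}\label{arith}

Put $y=t/2$ and $t_1=2t+t^2$. Then $f\in1+y\Z_2[[y]]$ and $f=(1+y)F$, where $F=f(t_1)$. Since $t_1/2=2y+2y^2$, the coefficient of $y^j$ in any integer power of $F$ has valuation at least $j/2$.

Suppose $2^Ef^m$ is integral through degree $i$. The coefficient of $t^i$ in $(1+y)^m=f^mF^{-m}$ has valuation at least $-\max_j(\min(E,i-j)+j/2)\ge-(E+i)/2$. Hence
\begin{equation}\label{inv}E\ge i-2\nu\tbinom mi.\end{equation}

\begin{proof}[Proof of Lemma \ref{newton}] The Newton polygon of $\ell(t)=\log(1+t)$ has vertices $(2^j,-j)$. That of $\ell^m$ is its dilation by $m$, which gives the first assertion. Put $\bar g(D)=g_m(D-m)$, so that $\bar g(2D)=\bar g(D)+m$.

We use the trace operator familiar from Iwasawa theory,
$$(\operatorname{Tr}P)(t_1)=\tfrac12\big(P(t)+P(-2-t)\big),$$
on series converging in the open 2-adic unit disc. It satisfies $\operatorname{Tr}\ell^m=2^{-m}\ell^m$. The elements $t$ and $-2-t$ have sum $-2$ and product $-t_1$. So the coefficient of $t_1^j$ in $\operatorname{Tr}t^k$ is an integer of valuation at least $k-2j-1$.

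Let $2^E\ell^m$ be integral through degree $D=m+i$, and put $\Delta=\max(0,\bar g(D)-E)$. For $k>D$ its coefficient of $t^k$ has valuation at least $-\Delta-(k-D)$. Applying $\operatorname{Tr}$, we find that
\begin{equation}\label{descent}
2^{E-m}\ell^m\text{ is integral through degree }D'=\lfloor(D-\Delta-1)/2\rfloor.
\end{equation}
It remains to show that $\Delta=O(\log2m)$.

If $D\le2m$, then $\Delta\le2\log_2m$ by (\ref{inv}). Let $D>2m$ and $\Delta>0$. The first vertex gives $E\ge m$, so $\Delta\le(D-2m)/2$. If $D'<m$, this forces $\Delta<1$. Otherwise $2^jm\le D'<2^{j+1}m$ for some $j\ge0$, and the slope of $\bar g$ on $[2D',D]$ is at most $2^{-j-1}$. The number $\Delta'$ attached to $(E-m,D')$ then satisfies
$$\Delta'+3\ge\bar g(2D')-E+3\ge(1-2^{-j-1})(\Delta+3).$$
Repeat with $(E-m,D')$. The values of $j$ strictly decrease, and $\prod_{j\ge0}(1-2^{-j-1})>1/4$. Hence $\Delta+3\le4(2\log_2m+4)$.
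\end{proof}

\begin{proof}[Proof of Lemma \ref{perturb}] We may assume $m_1=m-m_0\ne0$. All series are taken modulo $y^{l+1}$. For $1\le j\le l$ we have $\nu\binom{\pm m_1}j\ge v-q$. So every $y$-coefficient of $P=f^m-f^{m_0}$ has valuation at least $v-q$, and the coefficient of $y^j$ in $F^{-m_1}-1$ has valuation at least $v-q+j/2$. In particular, $2^EP$ is integral in $t$ through degree $\min(l,i_1)$, where $i_1=E+v-q$. It therefore suffices to prove that $i_1\ge l-O(q)$.

For $1\le i\le l$ we have $\nu\binom mi\le\max_{0\le j<i}\nu(m-j)$. This is at most $v$, and is less than $q$ if $i\le m_0$. By (\ref{inv}),
$$E\ge l-2-2v\qquad\text{and}\qquad E\ge\min(m_0,l-2)-2q.$$
So we may assume that $v>3q$ and $m_0<l-2$, and then $i_1\ge m_0$.

Suppose $l-i_1>Cq$, with $C$ a large constant. Then $2^Ef^{m_0}$ is integral through degree $i_1$. If $m_0\ge1$, Lemma \ref{newton} gives $g_{m_0}(i_1)\le E+O(q)$, and the slope of $g_{m_0}$ beyond $i_1$ is at most $1/2$. Consequently, for $i_1<i\le l-2$, the coefficient of $y^i$ in $f^{m_0}$ has valuation at least
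$$v+(i-i_1)/2-O(q).$$
This is trivially so if $m_0=0$. The same bound holds for $f^m$, by hypothesis. For large $C$, the coefficients of $y^i$ in $P$ with $l-2-2q\le i\le l-2$ thus have valuation greater than $v$.

It follows that the coefficient of $y^{l-2}$ in $PF^{-m}$ has valuation greater than $v$. On the other hand,
$$PF^{-m}=(1+y)^m-(1+y)^{m_0}F^{-m_1}.$$
Since $l-2-m_0>2q$, the second term contributes to that coefficient with valuation greater than $v$. The first contributes $\binom m{l-2}$, whose valuation is at most $v$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} J. F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. 62 (1966).
\bibitem{J4} J. F. Adams, \emph{On the groups $J(X)$, IV}, Topology 5 (1966).
\bibitem{BS} J. C. Becker and R. E. Schultz, \emph{Equivariant function spaces and stable homotopy theory I}, Comment. Math. Helv. 49 (1974).
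\bibitem{BHS} R. Burklund, J. Hahn and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023); arXiv:1910.14116.
\bibitem{Ch} K. Chang, \emph{A $v_1$-banded vanishing line for the mod 2 Moore spectrum}, arXiv:2009.02834.
\bibitem{Cr0} M. C. Crabb, \emph{$\Z/2$-homotopy theory}, London Math. Soc. Lecture Note Series 44 (1980).
\bibitem{Cr} M. C. Crabb, \emph{Immersing projective spaces in Euclidean space}, Proc. Roy. Soc. Edinburgh Sect. A 117 (1991).
\bibitem{CK} M. C. Crabb and K. Knapp, \emph{James numbers}, Math. Ann. 282 (1988).
\bibitem{D74} D. M. Davis, \emph{Generalized homology and the generalized vector field problem}, Quart. J. Math. Oxford 25 (1974).
\bibitem{D} D. M. Davis, \emph{Some new immersion results for complex projective space}, arXiv:math/0602472.
\bibitem{DM1} D. M. Davis and M. Mahowald, \emph{The geometric dimension of some vector bundles over projective spaces}, Trans. Amer. Math. Soc. 205 (1975).
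\bibitem{DM} D. M. Davis and M. Mahowald, \emph{Immersions of complex projective spaces and the generalized vector field problem}, Proc. London Math. Soc. 35 (1977).
\bibitem{DM2} D. M. Davis and M. Mahowald, \emph{The image of the stable $J$-homomorphism}, Topology 28 (1989).
\bibitem{F} M. Fujii, \emph{$K_O$-groups of projective spaces}, Osaka J. Math. 4 (1967).
\bibitem{G} V. Giambalvo, \emph{On $\langle8\rangle$-cobordism}, Illinois J. Math. 15 (1971).
\bibitem{Mah} M. Mahowald, \emph{The order of the image of the $J$-homomorphism}, Bull. Amer. Math. Soc. 76 (1970).
\bibitem{May} K. H. Mayer, \emph{Elliptische Differentialoperatoren und Ganzzahligkeitss\"atze f\"ur charakteristische Zahlen}, Topology 4 (1965).
\bibitem{Mil} R. J. Milgram, \emph{Immersing projective spaces}, Ann. of Math. 85 (1967).
\bibitem{Muk} A. Mukherjee, \emph{Embedding complex projective spaces in Euclidean space}, Bull. London Math. Soc. 13 (1981).
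\bibitem{O} H. \=Oshima, \emph{On stable James numbers of stunted complex or quaternionic projective spaces}, Osaka J. Math. 16 (1979).
\bibitem{P} P. Pstr\c{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).
\bibitem{SS} B. J. Sanderson and R. L. E. Schwarzenberger, \emph{Non-immersion theorems for differentiable manifolds}, Proc. Cambridge Philos. Soc. 59 (1963).
\bibitem{SiS} F. Sigrist and U. Suter, \emph{On immersions of $CP^n$ in $\R^{4n-2\al(n)}$}, Lecture Notes in Math. 673, Springer (1978).
\bibitem{T} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Studies 49 (1962).
\end{thebibliography}
\end{document}
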